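\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jy}{\langle y\rangle}
\allowdisplaybreaks

\begin{document}

\title[Blow-up of the entropy for compressible Navier--Stokes]{Finite time blow-up of the entropy for viscous and heat conductive gases in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the entropy of a viscous and heat conductive ideal gas in $\mathbb R^3$, with constant transport coefficients, can become infinite in finite time from smooth data without vacuum. For every adiabatic exponent $\gamma>1$ and every sufficiently large heat conductivity, we construct solutions whose density blows up at a point while the entropy there tends to $-\infty$. For arbitrary transport coefficients and $\gamma$ close to $1$, we construct solutions whose entropy tends to $+\infty$. The data are constant outside a ball, and the blow-up is stable modulo finitely many directions, without symmetry assumptions. The solutions converge to exact backward self-similar solutions of the full Navier--Stokes system, in which viscosity and heat conduction scale like inertia. These are obtained by matching and a two-parameter shooting argument, and are localized by weighted energy estimates.
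\end{abstract}

\maketitle

\section{Introduction}

The motion of a viscous and heat conductive ideal gas in $\mathbb R^3$ is governed by
\begin{gather}
\partial_t\rho+\dv(\rho u)=0,\label{E1}\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=\mu\Delta u+(\mu+\lambda)\nabla\dv u,\label{E2}\\
c_v\rho(\partial_t\theta+u\cdot\nabla\theta)+p\dv u=\kappa\Delta\theta+\mathcal Q(\nabla u).\label{E3}
\end{gather}
Here $\rho,u,\theta$ are the density, velocity and temperature, $p=R\rho\theta$, and
$$\mathcal Q(\nabla u)=\tfrac\mu2|\nabla u+(\nabla u)^T|^2+\lambda(\dv u)^2.$$
The coefficients are constants with $\mu,\kappa,c_v,R>0$ and $2\mu+3\lambda\ge0$. The adiabatic exponent is $\gamma=1+R/c_v$, and up to an additive constant the specific entropy is
\begin{equation}\label{ENT}
s=c_v\big(\log\theta-(\gamma-1)\log\rho\big).
\end{equation}

Smooth solutions without vacuum exist for a short time \cite{Nash,VH}. They are global in one dimension \cite{KS}, and in three dimensions near a constant state \cite{MN}. Local and small energy theories allowing vacuum are due to Cho--Kim \cite{CK} and Huang--Li \cite{HL}. Feireisl--Wen--Zhu \cite{FWZ} showed that a singularity requires the density or the temperature to become unbounded.

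Much less is known about the entropy. If $\kappa=0$, it does not decrease along particle paths, so it stays above its initial infimum. If $\kappa>0$, this argument fails. The blow-up theorems of Xin \cite{Xin} and Xin--Yan \cite{XY} show that bounded entropy is a real restriction when vacuum is present. Li and Xin studied this restriction for densities vanishing at far fields. They proved that the entropy stays bounded if the density decays no faster than $|x|^{-2}$, in one dimension \cite{LX1,LX2} and in three dimensions \cite{LX3}. They also proved that faster decay makes it unbounded at once in one dimension \cite{LX4}. The three-dimensional bounds in \cite{LX3} hold on time intervals where the solution is known to be strong, and depend on $\int\|\nabla u\|_\infty^2dt$. They leave open whether the entropy of a smooth flow can diverge in finite time. That question is open even if there is no vacuum at all.

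The known singularities without vacuum do not answer it. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS1,MRRS2} constructed implosions for the isentropic Navier--Stokes equations; see \cite{BCG,CGSS,SWWZ} for further exponents, positive densities and non-radial data. Very recently Gu and Huang \cite{GH} obtained radial implosions for the full system \eqref{E1}--\eqref{E3}. In all these works the profile is an isentropic solution of the \emph{Euler} equations, and dissipation is a vanishing perturbation. The method is confined to $1<\gamma<1+2/\sqrt3$, and the entropy in \cite{GH} remains bounded. A singularity that keeps the dissipation at leading order calls for a backward self-similar solution of \eqref{E1}--\eqref{E3} itself. For these we know only of nonexistence results, such as those of Germain--Iwabuchi--L\'eger \cite{GIL} in the parabolic scaling.

In this paper we construct such solutions and use them to show that both entropy bounds can fail in finite time. In particular, we obtain blow-up for every $\gamma>1$.

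We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb R^3)$ and $\jy=(1+|y|^2)^{1/2}$. The relation $F\simeq G$ means $C^{-1}G\le F\le CG$. Set
\begin{equation}\label{PAR}
\nu=2\mu+\lambda,\qquad \varepsilon=\frac{R\nu}{\kappa},\qquad \varpi=\frac{c_v\nu}{\kappa},\qquad\text{so that }\varepsilon=(\gamma-1)\varpi .
\end{equation}
We work in either of two regimes, in both of which $\varepsilon$ is small.
\begin{itemize}
\item[(A)] $\mu,\lambda,c_v,R$ are arbitrary, hence so is $\gamma>1$, and $\kappa$ is sufficiently large in terms of them.
\item[(B)] $\mu,\lambda,c_v,\kappa$ are arbitrary, and $\gamma-1=R/c_v$ is sufficiently small in terms of them.
\end{itemize}

Fix a far field state $\rho_\infty,\theta_\infty>0$. We use the following form of the classical local theory.

\begin{theorem}[Local well-posedness, see \cite{VH,MN}]\label{LWP}
Let $m\ge4$, $(\rho_0-\rho_\infty,u_0,\theta_0-\theta_\infty)\in H^m$, $\inf\rho_0>0$ and $\inf\theta_0>0$. Then \eqref{E1}--\eqref{E3} has a unique solution with these data, which is continuous in $H^m$ and has $\rho,\theta$ bounded below by positive constants. It exists for a time depending only on the $H^m$ norm and the lower bounds of the data. Higher Sobolev regularity persists, and solutions obeying common such bounds depend continuously in $L^2$ on their data.
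\end{theorem}

Our first result provides the profiles.

\begin{theorem}[Self-similar solutions]\label{PROFILE}
Assume (A) or (B). There are $\beta\in(\frac12,1)$ and smooth radial functions $\bar\varrho,\bar U,\bar\Theta$ on $\mathbb R^3$, with $\bar U$ a radial vector field, such that
\begin{equation}\label{SS}
\rho=\frac{\nu\bar\varrho(y)}{(T-t)^{2\beta-1}},\quad u=\frac{\bar U(y)}{(T-t)^{1-\beta}},\quad
R\theta=\frac{\bar\Theta(y)}{(T-t)^{2-2\beta}},\quad y=\frac{x}{(T-t)^\beta},
\end{equation}
solves \eqref{E1}--\eqref{E3} for $t<T$. With $k=2-1/\beta\in(0,1)$,
\begin{equation}\label{PB1}
\bar\varrho\simeq\jy^{-k},\qquad\bar\Theta\simeq\jy^{2-2/\beta},\qquad(\beta y+\bar U)\cdot y\simeq|y|^2,
\end{equation}
and for all $n\ge0$,
\begin{equation}\label{PB2}
|\nabla^n\bar\varrho|\le C_n\bar\varrho\jy^{-n},\quad|\nabla^n\bar\Theta|\le C_n\bar\Theta\jy^{-n},\quad|\nabla^n\bar U|\le C_n\jy^{1-1/\beta-n}.
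\end{equation}
As $\varepsilon\to0$, one has $1-\beta\simeq\varepsilon^{1/4}$ in case (A) and $1-\beta\simeq\varepsilon^{1/2}$ in case (B).
\end{theorem}

The main result is the following.

\begin{theorem}[Blow-up of the entropy]\label{MAIN}
Assume (A) or (B), and let $\beta,k$ be as above. For every sufficiently small $T>0$ there are smooth data with $\rho_0,\theta_0>0$, equal to $(\rho_\infty,0,\theta_\infty)$ for $|x|\ge2$, whose solution is smooth on $\mathbb R^3\times[0,T)$ and has the following properties.

(i) After the rescaling \eqref{SS}, it converges locally uniformly to $(\bar\varrho,\bar U,\bar\Theta)$ as $t\uparrow T$. Moreover,
$$\rho\simeq1+\big((T-t)^\beta+|x|\big)^{-k},\quad\|\theta(t)\|_\infty\simeq(T-t)^{2\beta-2},\quad\|\nabla u(t)\|_\infty\simeq(T-t)^{-1}.$$

(ii) The entropy satisfies
$$s(0,t)=c_v\alpha\log\frac1{T-t}+O(1),\qquad\alpha=2-2\beta-(\gamma-1)(2\beta-1),$$
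with $\alpha<0$ in case (A) and $\alpha>0$ in case (B). Thus $s(0,t)\to-\infty$ in case (A), and $s(0,t)\to+\infty$ in case (B).

(iii) There are an integer $m$ and a finite dimensional space $\mathcal E\subset C_c^\infty(\mathbb R^3;\mathbb R^5)$ with the following property. For every $h\in C_c^\infty$ that is small enough in $H^m$, there is $e\in\mathcal E$ such that (i) and (ii) hold for the solution whose initial value of $(\log\rho,u,\theta)$ is $(\log\rho_0,u_0,\theta_0)+h+e$.
\end{theorem}

\begin{remark}[The role of heat conduction]
In case (A) heat leaves the collapsing region so fast that the compression is nearly isothermal. The resulting loss of the lower entropy bound is impossible when $\kappa=0$. The temperature grows very slowly: for any given $\gamma>1$ and $q<\infty$, we have $\theta\in L^q(0,T;L^\infty)$ once $\kappa$ is large. In case (B) viscous heating dominates.
\end{remark}

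\begin{remark}[Scope]
Case (A) includes the range $\gamma\ge1+2/\sqrt3$, which the method of \cite{MRRS2,GH} does not reach. We do not treat all values of the coefficients, and we do not claim that the blow-up occurs for an open set of data. Our solutions have no vacuum, so they lie outside the class of \cite{LX3}.
\end{remark}

The profile describes a thin dense shell that collapses at high Mach number. Ahead of the shell, viscosity compresses a nearly pressureless core. The density therefore grows as fast as the length scale shrinks, and the Reynolds number stays constant. This distinguishes the flow from Guderley's inviscid converging shock \cite{Gud}. Behind the shell, the gas is shed supersonically. We solve the core and the shell as two limit problems. A topological argument of Wa\.zewski type then selects $\beta$ and the Mach number so that two rapidly growing modes, one viscous and one thermal, are absent at infinity. No Euler profile and no numerical input is used.

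The localization follows the general scheme of finite codimensional stability in \cite{MRRS2,BCG,CGSS}, except that dissipation is now part of the linearized operator. We use the decreasing weight of Chen--Cialdea--Shkoller--Vicol \cite{CCSV} to obtain damping from an outgoing flow. As in \cite{GH}, we compare the density with the profile plus a constant.

Section \ref{S2} proves Theorem \ref{PROFILE}. Section \ref{S3} contains the a priori estimates near the profile, and Section \ref{S4} proves Theorem \ref{MAIN}. Some elementary calculations are collected in the appendix.

\section{Construction of the self-similar profile}\label{S2}

In this section we drop the bars, and write $r=|y|$ and $\bar U=U(r)y/r$. Put
\begin{gather*}
V=\beta r+U,\qquad B=\frac Vr,\qquad W=-\frac Ur=\beta-B,\qquad Z=U',\qquad D=Z-2W,\\
P=\varrho\Theta,\qquad G=D-P,\qquad Q=\nu^{-1}\big(2\mu(Z^2+2W^2)+\lambda D^2\big)\ge0 .
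\end{gather*}
For radial fields the viscous force is $\nu\nabla\dv u$. Hence \eqref{SS} is a solution if and only if
\begin{equation}\label{ODE}
\begin{aligned}
V\varrho'&=\varrho(1-2\beta-D),\qquad G'=\varrho\big(VZ+(1-\beta)U\big),\\
\Theta''+\tfrac2r\Theta'&=\varpi\varrho\big((2-2\beta)\Theta+V\Theta'\big)+\varepsilon(PD-Q).
\end{aligned}
\end{equation}

The shooting parameters are $\Lambda\in[0,4]$ and $\eta$, which ranges over a compact subinterval of $(0,\infty)$. They determine a small number $c$, the inverse Mach number, and the exponent $\beta$ by
\begin{equation}\label{SCAL}
\varepsilon=\eta c^4\ \text{ in case (A)},\qquad\varepsilon=\eta c^2\ \text{ in case (B)},\qquad\beta=1-\Lambda c .
\end{equation}
As $c\to0$, the pair $(\varpi,\varepsilon/c^2)$ tends to $(\varpi_*,\eta_*)$, which is $(0,0)$ in case (A) and $(\varpi,\eta)$ in case (B). Write $\Theta=c^2\hat\Theta$.

Given $\varrho(0),\hat\Theta(0)>0$, system \eqref{ODE} has near $r=0$ a unique solution for which $\varrho,W,\hat\Theta$ are analytic in $r^2$. It satisfies $D(0)=1-2\beta$ and depends continuously on the parameters, up to $c=0$; see the appendix. We continue it in the variable $\sigma$ given by $dr/d\sigma=V$, and denote $d/d\sigma$ by a dot. With
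$$j=\varrho V,\qquad q=jV,\qquad\xi=-r\Theta'/\Theta,$$
the equations become
\begin{equation}\label{SIG}
\begin{gathered}
\dot V=V(\beta+Z),\qquad\dot j=j(1+\beta-2B),\qquad\dot G=qZ-(1-\beta)jrW,\\
\dot\Theta=-B\xi\Theta,\qquad\dot P=P(1-2\beta-D-B\xi),\\
\dot\xi=B(\xi^2-\xi)+\varpi q\xi-jr\big(2\varpi(1-\beta)+\varepsilon D\big)+\varepsilon rVQ/\Theta .
\end{gathered}
\end{equation}

\subsection{The viscous core}
For $c=0$ we have $\beta=1$ and $P=0$, and the equations for $(\varrho,U)$ decouple.

\begin{proposition}\label{CORE}
For $c=0$, the solution $(\varrho,U)$ exists for all $\sigma$. As $\sigma\to\infty$,
$$r\to r_*<\infty,\qquad V\to0,\qquad q\to0,\qquad D\to-1-P_*\quad\text{with }P_*>4 .$$
Moreover, $\int_0^{r_*}j\,dr<\infty$.
\end{proposition}

\begin{proof}
We have $W(0)=1/3$, $Z=-W-rW'$ and $(r^4W')'=-r^3D'=-r^3jZ$. As long as $Z<0$, this gives $W'>0$ and $Z\le-1/3$. These inequalities therefore persist. Since $V$ stays positive, $1/3\le W<1$. By \eqref{SIG},
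$$\dot D=qZ\le-q/3,\qquad\dot q=q(5+D-4B).$$
If $D\le-6$, then $6\dot q\le qD\le qZ=\dot D$, so $6q-D$ is nonincreasing. Hence $D$ is bounded, the solution is global in $\sigma$, and $\int j\,dr=\int q\,d\sigma<\infty$.

Since $j$ increases, $V=q/j$ and $B$ are integrable at $\sigma=\infty$. Thus $r\to r_*<\infty$, and $V\to0$ because $\dot V$ is bounded. If $D\ge-5$ for all $\sigma$, then $\log q$ would be bounded below as $\sigma\to\infty$, which contradicts the integrability of $q$. So $\lim D<-5$, and then $q\to0$.
\end{proof}

The scaling $(\varrho,U)\mapsto(L^2\varrho(Lr),L^{-1}U(Lr))$ preserves these equations. We fix $\varrho(0)$, for all $c$, so that $r_*=1$. Along the core solution, let $\Psi$ solve
$$\Psi''+\tfrac2r\Psi'=\varpi_*j\Psi'-Q,\qquad\Psi(0)=\Psi'(0)=0 .$$
Here $j$ is integrable and $Q$ is bounded. Also $Q>0$ for $r>0$, since $Z\ne-W$. Hence $\Psi\in C^1[0,1]$ and $\Psi'<0$ on $(0,1]$. For all $c$ we choose $\hat\Theta(0)=1-\eta_*\Psi(1)$. For $c=0$ this gives $\hat\Theta=1+\eta_*(\Psi-\Psi(1))\ge1$, so that
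$$\hat\Theta\to1,\qquad\xi\to\xi_*:=-\eta_*\Psi'(1)\qquad\text{as }\sigma\to\infty .$$
For given $\varepsilon$, the solution of \eqref{ODE} now depends only on $(\Lambda,\eta)$.

\subsection{The shell}
Near $r=1$, the quantities $J=cj$ and $V/c$ become of order one. The limit problem is
\begin{equation}\label{LAY}
\dot J=2J,\quad\dot P=-P(1+D),\quad\dot G=J\big(v(D+2)-\Lambda\big),\quad\dot\xi=\varpi_*J(v\xi-2\Lambda),
\end{equation}
where $D=G+P$ and $v=J/P$. By Lemma \ref{BB}, it has a solution that is analytic in $J$ and satisfies $(P,G,\xi)=(P_*,-1-P_*,\xi_*)$ at $J=0$. This solution depends continuously on $(\Lambda,\eta)$. We call it the \emph{shell solution}.

\begin{proposition}\label{MATCH}
Let $c\to0$ while $(\Lambda,\eta)$ converges, and regard the solution of \eqref{ODE} as a function of $J=cj$. Then $(r,\hat\Theta)\to(1,1)$ and $(P,G,\xi)$ converges to the shell solution. The convergence is uniform on every compact interval of $J>0$ on which the shell solution exists. In case (A), $\xi=O(c^2)$ on such an interval.
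\end{proposition}

\begin{proof}
Put $n=1/P$, $P_1=(P_*+4)/2>4$, and
$$\mathsf d=|r-1|+|\hat\Theta-1|+|G+1+P_*|+|\xi-\xi_*|+V .$$
From \eqref{SIG} and the definitions,
\begin{equation}\label{NN}
\dot n=1+n(2\beta-1+G+B\xi),\qquad V=c\hat\Theta Jn,\qquad q=\hat\Theta J^2n .
\end{equation}
Fix $\delta>0$ so small that, whenever $\mathsf d\le\delta$ and $c$ is small,
$$1-(P_*+1)n\le\dot n\le1-P_1n,\qquad J\le\dot J\le2J .$$
Let $\delta_1\ll\delta$. Choose $\sigma_0$ at which the core solution has $\mathsf d+q<\delta_1$. The same inequality holds for small $c$. Also $J(\sigma_0)\simeq c$ and $n(\sigma_0)\simeq c^{-2}$, with constants depending on $\sigma_0$. For $\sigma\ge\sigma_0$, as long as $\mathsf d\le\delta$, we get
$$\frac1{P_*+1}\le n\le n(\sigma_0)e^{-P_1(\sigma-\sigma_0)}+\frac14,\qquad J\le J(\sigma_0)e^{2(\sigma-\sigma_0)} .$$
By \eqref{NN}, while in addition $J\le1$,
\begin{equation}\label{QV}
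q+V\le C\delta_1e^{-(P_1-4)(\sigma-\sigma_0)}+CJ .
\end{equation}
The lower bound on $n$ shows that $D,Z,Q$ are bounded. So by \eqref{SIG}, the derivatives of $r,\hat\Theta,G,\xi$ are $O(q+V+J)$. Integration gives $\mathsf d\le C(\delta_1+J)$, with $C$ independent of $\delta_1$. By continuity this estimate holds up to a value $J=J_0>0$ that is independent of $\delta_1$. In that range,
$$n\le C_{\sigma_0}c^{-2}(c/J)^{P_1/2}+\tfrac14 ,$$
and the first term tends to zero for fixed $J$ because $P_1>4$.

In the variables $(r,J,n,G,\hat\Theta,\xi)$, system \eqref{SIG} depends smoothly on $c$, $\Lambda$, $\varpi$ and $\varepsilon/c^2$, up to $c=0$. Hence subsequences converge locally uniformly on $(0,J_0]$. Since $\delta_1$ is arbitrary, every limit has $r=\hat\Theta=1$, solves \eqref{LAY}, and satisfies $n\le1/4$ and $|G+1+P_*|+|\xi-\xi_*|\le CJ$.

Only the shell solution has these properties. Indeed, \eqref{LAY} gives
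$$2J\frac{dn}{dJ}=1+(1+G)n,\qquad2\frac{dG}{dJ}=Jn(G+2)+J-\Lambda .$$
Let $(\tilde n,\tilde G)$ be the difference of two such solutions, and take suprema over $(0,J]$ with $J$ small. Since $1+G\le-4$, we have $\sup|\tilde n|\le C\sup|\tilde G|\le CJ^2\sup(|\tilde n|+|\tilde G|)$, so the difference vanishes. Then $\xi$ is determined by a regular linear equation in $J$. Beyond $J_0$, convergence follows from continuous dependence.

In case (A), $\varpi+\varepsilon=O(c^4)$. The linear equation for $\hat\Theta'$ then gives $\xi(\sigma_0)=O(c^2)$. For $\sigma\ge\sigma_0$ we have $|\dot\xi|\le C(q+V)|\xi|+Cc^2(V+J)$, and $q+V+J$ has bounded integral by \eqref{QV}. Gr\"onwall's inequality gives the last assertion.
\end{proof}

For the shell solution put $z=D+2$. Then $(v,z)\to(0,1)$ as $J\to0$, and
\begin{equation}\label{VZ}
\dot v=v(1+z),\qquad\dot z=J\Big[\Big(v-\frac1v\Big)z+\frac1v-\Lambda\Big].
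\end{equation}
These equations do not involve $\eta$.

\begin{proposition}\label{SHELL}
There are $\Lambda_0>0$ and $M_0$ with the following property. For each $M\ge M_0$ there is an interval $[\Lambda_-,\Lambda_+]\subset[\Lambda_0,4]$ on which the shell solution satisfies $-\frac12\le z\le\frac32$ until $v$ reaches $M$. At that moment, $z=\frac32$ if $\Lambda=\Lambda_-$, and $z=-\frac12$ if $\Lambda=\Lambda_+$.
\end{proposition}

\begin{proof}
While $-\frac12\le z\le\frac32$, the solution continues and $\dot v\ge v/2$. The bracket in \eqref{VZ} is strictly increasing in $v$ when $z=\frac32$, and strictly decreasing in $v$ when $z=-\frac12$. If $\dot z$ vanished at the first contact with one of these lines, the sign of $\ddot z$ would place the orbit outside the strip just before the contact. So the first exit from the strip is transversal.

Let $\Lambda=0$. Then $\dot z>0$ at $z=0$, so $z$ stays positive. Once $v\ge2$ we have $\dot z\ge Jz$, so the orbit exits at the top. By transversality the same happens, with $v<M_0$, for all $\Lambda$ in some interval $[0,\Lambda_0]$. We may assume $M_0>2$.

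Let $\Lambda=4$ and $d=z-1$, so that $\dot d=J[(v-1/v)d+v-4]$. If $d>0$ at a point with $v\le1$, then $d$ would increase backward in $\sigma$, whereas $d\to0$ as $J\to0$. Also $\dot d<0$ when $d=0$ and $v\le2$. So $d\le0$ as long as $v\le2$. Then $\dot P=-Pd\ge0$, and $J=Pv\ge4v$. For $1\le v\le2$ this gives $\dot d\le-8$, while $\dot v\le2v$. Passing from $v=1$ to $v=2$ would lower $d$ by at least $4\log2>\frac32$. So the orbit exits at the bottom with $v\le2$.

The sets of $\Lambda\in[0,4]$ for which the orbit exits at the top, respectively at the bottom, with $v\le M$ are closed and disjoint. Let $\Lambda_+$ be the least element of the second set. Let $\Lambda_-$ be the largest element of the first set below $\Lambda_+$. For $\Lambda_\pm$ the exit occurs exactly at $v=M$, since an earlier exit would persist for nearby $\Lambda$.
\end{proof}

\subsection{The outer region}
Let $M\ge\max\{M_0,100\}$ and $\Lambda\in[\Lambda_-,\Lambda_+]$. By Propositions \ref{MATCH} and \ref{SHELL}, for small $c$ the function $B$ increases through the value $Mc$ at a point $r_1=1+o(1)$ of the shell. This point depends continuously on $(\Lambda,\eta)$, and $V,\varrho,\Theta>0$ on $(0,r_1]$. For $r\ge r_1$ we use
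$$\ell=\log\frac r{r_1},\qquad\partial=\frac d{d\ell},\qquad z=\frac ZW,\qquad\mathcal R=\varrho r^2=\frac{jr}B,\qquad\Gamma=\frac\Theta{r^2}.$$
At $\ell=0$ we have $W=1+o(1)$, $\Gamma=(1+o(1))c^2$ and $j\simeq c^{-1}$. The pair $(z,\xi)$ there tends to its value for the shell solution at $v=M$. All this is uniform in $(\Lambda,\eta)$. As checked in the appendix,
\begin{gather}
\partial B=-\partial W=(1+z)W,\quad\partial\log j=\frac{1-\beta+2W}B,\quad\partial\log\Gamma=-2-\xi,\label{O1}\\
\partial z=(z+1)(z-2)+\mathcal R\Big[z\Big(B-\frac\Gamma B\Big)-(1-\beta)+\frac\Gamma W\Big(\frac1B-2-\xi\Big)\Big],\label{O2}\\
\partial\xi=\xi^2-\xi+\varpi\mathcal R\big(B\xi-2(1-\beta)\big)+S,\qquad S=\varepsilon\mathcal R(2-z)W+\varepsilon\frac Q\Gamma .\label{O3}
\end{gather}

\begin{proposition}\label{OUTER}
There are $M$ and $0<\eta_0<\eta_1$ with the following property. For every small $\varepsilon$, some $(\Lambda,\eta)\in[\Lambda_-,\Lambda_+]\times[\eta_0,\eta_1]$ gives a solution that exists for all $\ell\ge0$ and satisfies
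\begin{equation}\label{BLOCK}
|z|\le\frac{10c}B,\qquad|\xi|\le\xi^\sharp:=\begin{cases}1/4&\text{in case (A)},\\10c/B&\text{in case (B)}.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Bounds in the block \eqref{BLOCK}.}
As long as \eqref{BLOCK} holds, $B$ increases, $|z|\le1/10$ and $|\xi|\le1/4$. From \eqref{O1},
$$\partial\log\mathcal R\ge1,\qquad\partial\log(\Gamma/W)=z-\xi-1,\qquad\partial\log(W^2/\Gamma)=\xi-2z .$$
Since $Q\le CW^2$, it follows that
\begin{equation}\label{BB1}
0<W\le e^{-9\ell/10},\quad\frac\Gamma W\le2c^2e^{-\ell/2},\quad\mathcal R\ge\frac{e^\ell}{Cc^2},\quad\frac Q\Gamma\le C\mathcal Re^{-\ell/2}.
\end{equation}
In particular $S>0$, and $B\ge1/2$ for $\ell\ge1$. The solution can be continued as long as it stays in the block.

Suppose $z=\pm10c/B$. Then $\pm1$ times the bracket in \eqref{O2} is at least
$$10c(1-2M^{-2})-4c-2c^2\big((Mc)^{-1}+3\big)\ge4c .$$
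As $c\mathcal R\to\infty$, we get $\pm\partial z>0$. The half-width $10c/B$ decreases, so the orbit leaves the block transversally.

We next show that exits through $\xi=\pm\xi^\sharp$ are also transversal, and that
\begin{equation}\label{SIDE}
\begin{gathered}
\xi<\xi^\sharp\ \text{ up to and including the exit, if }\eta=\eta_0,\\
\xi>-\xi^\sharp\ \text{ up to and including the exit, if }\eta=\eta_1 .
\end{gathered}
\end{equation}
An orbit that starts outside the block is regarded as exiting at $\ell=0$.

\emph{Step 2. Case (B).}
By \eqref{BB1}, $S\le C\eta c^2\mathcal R$. At $\xi=\pm10c/B$, equation \eqref{O3} gives $\pm\partial\xi\ge2\varpi c\mathcal R-C\eta c^2\mathcal R-1>0$. So the exit is transversal.

Choose $J_1>0$ such that $v<1$ for $J\le J_1$ and all $\Lambda\in[0,4]$. For the shell solution, the value of $\xi$ at $v=M$ is affine in $\eta$, with slope at least $-\Psi'(1)>0$. For $\eta=0$ we have $\xi\le0$ and $\dot\xi\le-\varpi\Lambda\dot J$, so this value is at most $-\varpi\Lambda_0J_1$. Fix $M$ with $20/M<\varpi\Lambda_0J_1$. If $\eta_0$ is small and $\eta_1$ is large, then at $\ell=0$ we have $\xi<-10/M$ for $\eta=\eta_0$, and $\xi>10/M$ for $\eta=\eta_1$. This gives \eqref{SIDE}.

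\emph{Step 3. Case (A).}
Fix $M=\max\{M_0,100\}$. In this step $C$ is independent of $\eta$, and $c$ is small in terms of $\eta_0,\eta_1$. Since $\partial B\ge1/3$ while $B\le1/2$,
$$\int_0^\ell\frac{d\ell'}B\le3\log\frac1c+2\ell,\qquad\int_0^\ell\frac{|z|W}B\,d\ell'\le12c\int_{Mc}^1\frac{dB}{B^2}\le1 .$$
By \eqref{O1}, $\partial\log(rW)=-z$ and $\partial\log(j/B^2)=(\Lambda c-2zW)/B$. Hence
$$|\log(rW)|+|\log(c^3j/B^2)|\le C+Cc\ell .$$
Let $\mathcal P=\varpi\mathcal RB=\varpi jr$, the local P\'eclet number. Then $\partial\mathcal P\ge\mathcal P$, and
\begin{equation}\label{PS}
\begin{gathered}
\mathcal P\simeq\eta cB^2e^{\ell+O(c\ell)},\qquad
C^{-1}\eta cBe^{-Cc\ell}\le S\le C\eta ce^{Cc\ell}\big(1+c/\hat\Theta\big),\\
\partial\xi=\xi^2+(\mathcal P-1)\xi-2\Lambda c\mathcal P/B+S,\qquad\xi|_{\ell=0}=O(c^2).
\end{gathered}
\end{equation}
Note also that $1/\hat\Theta\le2e^{\ell/4}$ in the block.

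While $\mathcal P\le4$, we have $\ell\le2\log(1/c)$, and the last two terms in the equation for $\xi$ are $O(c)$. Thus $\partial|\xi|\le(\mathcal P-\frac34)|\xi|+O(c)$. Since $\int\mathcal P\,d\ell\le4$ in this range, $\xi=O(c)$. So $|\xi|=1/4$ can occur only where $\mathcal P>4$. There $\ell\ge\frac13\log(1/c)$ and $S\le Ce^{-\ell/4}\mathcal P$. At $\xi=\pm1/4$ we therefore have $\pm\partial\xi\ge(\frac18-o(1))\mathcal P>0$, and the exit is transversal.

Let $\eta=\eta_0$. We claim that $\xi<\Lambda c$. Up to a first point where $\xi=\Lambda c$ we have $1/\hat\Theta\le2e^{4c\ell}$, so $S\le C\eta_0ce^{Cc\ell}$. At that point, since $B<1$,
$$\partial\xi\le-\Lambda_0c\big(\tfrac12+\mathcal P\big)+S .$$
If $\ell\le1/c$, then $S\le C\eta_0c<\Lambda_0c/2$ for a small fixed $\eta_0$. If $\ell\ge1/c$, then $S\le Ce^{-1/(4c)}\mathcal P<\Lambda_0c\mathcal P$. In both cases $\partial\xi<0$, which is a contradiction.

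Let $\eta=\eta_1$. For $\ell\le2$ we have $\xi=O(c)$ and $\partial\xi+\xi=S+O(c^2)$. Also $S\ge C^{-1}\eta_1c$ for $1\le\ell\le2$. So $\xi>40c$ at $\ell=2$, if $\eta_1$ is large and the orbit is still in the block. At any later point where $\xi=40c$,
$$\partial\xi\ge24c\mathcal P-40c+S .$$
This is positive if $\mathcal P\ge2$. If $\mathcal P\le2$, then $\ell\le2\log(1/c)$ and $S\ge C^{-1}\eta_1c>40c$, so it is again positive. Hence $\xi$ stays above $40c$, and \eqref{SIDE} follows.

\emph{Step 4. The topological argument.}
Suppose that every orbit exits. Let $(\Phi_1,\Phi_2)$ be the value of $(zB/(10c),\xi/\xi^\sharp)$ at the exit, with each component truncated to $[-1,1]$. By transversality this is a continuous map from the parameter rectangle to the boundary of $[-1,1]^2$. By Proposition \ref{SHELL}, $\Phi_1=1$ for $\Lambda=\Lambda_-$ and $\Phi_1=-1$ for $\Lambda=\Lambda_+$.

Let $l(\eta)$ be the affine function with $l(\eta_0)=-1$ and $l(\eta_1)=1$. By the Poincar\'e--Miranda theorem, $(\Phi_1,\Phi_2+l)$ has a zero. At this zero $\Phi_1=0$, so $|\Phi_2|=1$. Thus either $\Phi_2=1$ and $\eta=\eta_0$, or $\Phi_2=-1$ and $\eta=\eta_1$. Both contradict \eqref{SIDE}.
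\end{proof}

\subsection{Behavior at far fields}

\begin{proof}[Proof of Theorem \ref{PROFILE}]
Take the solution of Proposition \ref{OUTER}. The size of $1-\beta$ follows from \eqref{SCAL}. The solution is smooth, with $\varrho,\Theta>0$, and $B$ is bounded above and below by positive constants. From now on $\varepsilon$ is fixed.

We use the following observation. Suppose that $\partial\mathsf X=\mathcal R(A\mathsf X+F)$ for large $\ell$, where $A$ is uniformly positive definite, $|F|\le Ce^{-\delta\ell}$ with $\delta\ge0$, and $\mathsf X$ grows at most exponentially in $\ell$. Then $\mathsf X=O(e^{-\delta\ell})$. Indeed, $Y=e^{\delta\ell}|\mathsf X|$ satisfies $\partial Y\ge\mathcal R(bY-C)$ with $b>0$. If $Y$ ever exceeded $2C/b$, it would grow doubly exponentially, by \eqref{BB1}.

By \eqref{O2}, \eqref{O3} and \eqref{BB1},
$$\partial z=\mathcal R\big[\beta z-(1-\beta)+O(e^{-\ell/2})\big],\quad
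\partial\xi=\varpi\mathcal R\big[\beta\xi-2(1-\beta)+O(e^{-\ell/2})\big].$$
So $z=1/\beta-1+O(e^{-\ell/2})$ and $\xi=2/\beta-2+O(e^{-\ell/2})$. Also $\partial\log\varrho=(1-2\beta-D)/B=-k+O(W)$. Integration gives $W\simeq r^{-1/\beta}$ for large $r$, and \eqref{PB1}.

For the derivatives, put $\mathsf X=(z,\xi)$ and $\mathsf Y=(W,\Gamma/W,1/\mathcal R,W^2/(\Gamma\mathcal R))$, so that $\mathsf Y\to0$. The equations take the form $\mathcal R^{-1}\partial\mathsf X=\mathsf F(\mathsf X,\mathsf Y)$ with $\mathsf F$ smooth and $\mathsf F_{\mathsf X}\to\operatorname{diag}(\beta,\varpi\beta)$. The logarithmic derivatives of $\mathcal R$ and of the components of $\mathsf Y$ are smooth functions of $(\mathsf X,\mathsf Y)$. In particular, every $\partial^n\mathsf X$ grows at most exponentially. If $\partial^i\mathsf X$ is bounded for $i<n$, then $\partial^i\mathsf Y$ is bounded for $i\le n$, and
$$\mathcal R^{-1}\partial(\partial^n\mathsf X)=\big(\mathsf F_{\mathsf X}+O(\mathcal R^{-1})\big)\partial^n\mathsf X+O(1).$$
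The observation shows that $\partial^n\mathsf X$ is bounded. By induction, all $\ell$-derivatives of positive order of $\log W$, $\log\Theta$ and $\log\varrho$ are bounded. This is \eqref{PB2}.
\end{proof}

\section{Weighted a priori estimates near the profile}\label{S3}

The physical constants and the profile are now fixed. Put $\tau=-\log(T-t)$, $\tau_0=-\log T$ and $y=e^{\beta\tau}x$. For a solution of \eqref{E1}--\eqref{E3}, not necessarily radial, write
$$\rho=\nu e^{k\beta\tau}\varrho,\qquad u=e^{(1-\beta)\tau}U,\qquad R\theta=e^{(2-2\beta)\tau}\Theta,$$
where $k\beta=2\beta-1$. Set $a=1/\varrho$, $\bar a=1/\bar\varrho$, $Q=\mathcal Q/\nu$, and
$$\mathcal L=\nu^{-1}\big(\mu\Delta+(\mu+\lambda)\nabla\dv\big),\qquad\mathcal D=\partial_\tau+(\beta y+U)\cdot\nabla .$$
The perturbation $f=(\phi,w,\vartheta)=(\log(\varrho/\bar\varrho),\,U-\bar U,\,\Theta-\bar\Theta)$ satisfies
\begin{equation}\label{PERT}
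\begin{gathered}
\mathcal D\phi+\dv w=F_1,\\
\mathcal Dw+(1-\beta)w-a\mathcal Lw+\Theta\nabla\phi+\nabla\vartheta=F_2,\\
\mathcal D\vartheta+(2-2\beta)\vartheta-\varpi^{-1}a\Delta\vartheta+(\gamma-1)\Theta\dv w=F_3+F_4,
\end{gathered}
\end{equation}
where
\begin{align*}
F_1&=-w\cdot\nabla\log\bar\varrho,\\
F_2&=-w\cdot\nabla\bar U-\vartheta\nabla\log\bar\varrho+(e^{-\phi}-1)\bar a\mathcal L\bar U,\\
F_3&=-w\cdot\nabla\bar\Theta-(\gamma-1)\vartheta\dv\bar U+(e^{-\phi}-1)\bar a\big(\varpi^{-1}\Delta\bar\Theta+(\gamma-1)Q(\nabla\bar U)\big),\\
F_4&=(\gamma-1)a\big(Q(\nabla\bar U+\nabla w)-Q(\nabla\bar U)\big).
\end{align*}
By \eqref{PB1}, \eqref{PB2} and $\beta<1$, each coefficient $b(y)$ of $w$, $\vartheta$ or $e^{-\phi}-1$ in $F_1,F_2,F_3$ obeys
\begin{equation}\label{DEC}
|\nabla^ib|\le C_i\jy^{-1-i},\qquad i\ge0 .
\end{equation}

For an integer $m\ge6$ to be chosen, define the Hilbert space $X$ and a weaker norm by
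$$\|f\|_X^2=\sum_{i=0}^m\big\|\jy^{-(2-i)_+}\nabla^if\big\|_2^2,\qquad|f|_*=\|\jy^{-5}f\|_2 .$$
The space $C_c^\infty$ is dense in $X$, and $|\cdot|_*$ is compact with respect to $\|\cdot\|_X$. The Hardy and Sobolev inequalities give
\begin{equation}\label{EMB}
\begin{gathered}
\|f\|_X\simeq\|\nabla^2f\|_2+\|\nabla^mf\|_2+|f|_*,\\
\|\jy^{-1/2}f\|_\infty+\|\nabla f\|_6+\|\nabla f\|_{W^{m-3,\infty}}\le C\|f\|_X .
\end{gathered}
\end{equation}

Let $\zeta(x)\in[0,1]$ be smooth, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Take for $(\log\rho,u,\theta)$ at $t=0$ the sum of $\zeta$ times its value for \eqref{SS} and $1-\zeta$ times $(\log\rho_\infty,0,\theta_\infty)$. The corresponding perturbation $f_*$ vanishes for $|y|\le e^{\beta\tau_0}$. Elsewhere, $|\nabla^if_*|\le C_i|y|^{-i}(1+\log(|y|e^{-\beta\tau_0}))$. Hence
\begin{equation}\label{FSTAR}
\|f_*\|_X\le Ce^{-\beta\tau_0/2}.
\end{equation}
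We consider only data with $f(\tau_0)-f_*\in C_c^\infty$, $\|f(\tau_0)-f_*\|_\infty\le1$ and $\theta_0>0$. Since $\beta<1$, we can fix
\begin{equation}\label{OM}
\frac{k\beta}2=\beta-\frac12<\omega<\omega_1<\frac\beta2 .
\end{equation}

\begin{definition}
A solution is \emph{trapped} on an interval starting at $\tau_0$ if $\|f(\tau)\|_X\le e^{-\omega\tau}$ there.
\end{definition}

Throughout, $\tau_0$ is large in terms of $m$ and $\omega$, and no constant depends on $\tau_0$.

\subsection{Pointwise bounds on the density and temperature}

\begin{proposition}\label{PT}
There is $C_0$, independent of $m$ and $\omega$, such that a trapped solution satisfies
\begin{equation}\label{PW}
C_0^{-1}\le\frac{\varrho}{\bar\varrho+e^{-k\beta\tau}}\le C_0,\qquad0<\Theta\le C_0 .
\end{equation}
A solution that is trapped on a bounded interval $[\tau_0,\tau_1)$ extends smoothly beyond $\tau_1$.
\end{proposition}

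\begin{proof}
Both bounds hold at $\tau_0$. Let $\varrho_*=\bar\varrho+e^{-k\beta\tau}$. The continuity equations for $\varrho$ and $\bar\varrho$ give
$$\mathcal D\log\frac\varrho{\varrho_*}=-\dv w-\frac{\bar\varrho}{\varrho_*}w\cdot\nabla\log\bar\varrho-\frac{e^{-k\beta\tau}}{\varrho_*}\dv\bar U=O(e^{-\omega\tau}+e^{-k\beta\tau}),$$
because $\bar a\dv\bar U$ is bounded. Integration along trajectories proves the first bound. In particular,
\begin{equation}\label{AB}
C^{-1}\le a\le C\min\{\jy^k,e^{k\beta\tau}\},\qquad\phi\ge-C .
\end{equation}
By \eqref{PERT}--\eqref{EMB} and \eqref{AB},
$$\mathcal D\vartheta+\big(2-2\beta+(\gamma-1)\dv w\big)\vartheta-\varpi^{-1}a\Delta\vartheta=O\big(e^{-\omega\tau}+e^{(k\beta-2\omega)\tau}\big).$$
The right side and $\|\dv w\|_\infty$ have small time integrals, by \eqref{OM}. The maximum principle now bounds $\vartheta$.

Return to the original variables on the bounded time interval. There $\rho^{\pm1}$, $\theta$ and $\nabla(\log\rho,u,\theta)$ are bounded, and $\nabla^2(\log\rho,u,\theta)$ is bounded in $H^{m-2}$. Let $I$ be the squared $L^2$ norm of $(\log(\rho/\rho_\infty),u,\theta-\theta_\infty)$. The equations and interpolation give $I'\le C(I+1)$. Since $\mathcal Q\ge0$, the minimum principle bounds $\theta$ from below. Theorem \ref{LWP} then continues the solution.
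\end{proof}

\subsection{Weighted estimates of higher derivatives}
Let $\bar V=\beta y+\bar U$. In the notation of Section \ref{S2}, the symmetric matrix $\nabla\bar V$ has eigenvalues $V'$ and $V/r$. They are uniformly positive near the origin and near infinity, and $V>0$ in between. So there are $b_0>0$ and a smooth radial nondecreasing function $\psi$, constant near $0$ and near $\infty$, such that
\begin{equation}\label{PSI}
\nabla\bar V+(\bar V\cdot\nabla\psi)I\ge b_0I .
\end{equation}
Set $\chi_2=1$, $\chi_m=e^{-2m\psi}$, $E_n=\int\chi_n|\nabla^nf|^2dy$ and $E=E_2+E_m$. Then $E+|f|_*^2\simeq\|f\|_X^2$.

\begin{proposition}\label{EN}
There is $m$, independent of $\omega$, such that every trapped solution satisfies
\begin{equation}\label{LY}
\frac{dE}{d\tau}+2\omega_1E\le C|f|_*^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $n\in\{2,m\}$, apply $\nabla^n$ to \eqref{PERT}, multiply by $\chi_n\nabla^nf$ and integrate. Since $\nabla^2f$ lies in every Sobolev space, a cutoff at infinity justifies the integrations by parts. Let
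$$\mathcal A_n=\int\chi_na\Big(\frac\mu\nu|\nabla^{n+1}w|^2+\frac1\varpi|\nabla^{n+1}\vartheta|^2\Big)dy,\qquad\mathcal A=\mathcal A_2+\mathcal A_m .$$
Call a quantity \emph{negligible} if, for each $\delta>0$ and all large $\tau_0$, it is bounded by $\delta(\|f\|_X^2+\mathcal A)+C_\delta|f|_*^2$. The product of a factor bounded by $C(\|f\|_X+\mathcal A^{1/2})$ and a factor with negligible square is negligible. We use two facts.

(N1) For $\delta'>0$ and $i<m$, the quantity $\|\jy^{-(2-i)_+-\delta'}\nabla^if\|_2^2$ is negligible. So is $\|\jy^{-\delta'}\nabla^m(w,\vartheta)\|_2^2$. To see this, use the extra decay outside a large ball, and interpolation inside it, recalling that $a\ge C^{-1}$.

(N2) Consider a product of two or more derivatives of $f$, each of order between $1$ and $m$, with total order at most $m+1$. By \eqref{EMB} its $L^2$ norm is at most $C\|f\|_X^2$, unless it consists of exactly two first derivatives. In that case the bound holds after multiplication by $\jy^{-1}$, and below such a pair always comes with this factor. By \eqref{AB} and \eqref{OM}, $\|a^{1/2}\|_\infty\|f\|_X\to0$ as $\tau_0\to\infty$. So the squared $L^2$ norm of such a product is negligible, even after multiplication by $a^{1/2}$.

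\emph{Transport.} The terms with $w\cdot\nabla f$ are $O(\|f\|_X^3)$, after one integration by parts in the leading term. Terms in which two or more derivatives fall on $\bar U$ are negligible by (N1). What remains of $\mathcal Df$ contributes at least
$$\frac12\frac{dE_n}{d\tau}+\int\chi_n\Big(n\lambda_{\min}(\nabla\bar V)-\frac12\dv\bar V-\frac12\bar V\cdot\nabla\log\chi_n\Big)|\nabla^nf|^2dy .$$
The bracket equals $\beta/2+O(\jy^{-1})$ for $n=2$. By \eqref{PSI} it is at least $mb_0-C$ for $n=m$, with $C$ independent of $m$. The terms $(1-\beta)w$ and $(2-2\beta)\vartheta$ have a good sign.

\emph{The terms $F_1,F_2,F_3$.} By \eqref{DEC} and (N1), $\|\nabla^nF_1\|_2^2$ is negligible. The derivatives of $\phi\mapsto e^{-\phi}-1$ are bounded for $\phi\ge-C$. So $\nabla^n(F_2,F_3)$ is a sum of terms covered by (N2) and of terms $g$ with $\|\jy g\|_2\le C\|f\|_X$. The latter are multiplied by $\nabla^n(w,\vartheta)$, and the result is negligible by (N1).

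\emph{Diffusion and $F_4$.} Schematically,
$$\nabla^n(a\mathcal Lw)=a\mathcal L\nabla^nw+\nabla a\,\nabla^{n-1}\mathcal Lw+\nabla\big([\nabla^{n-1},a]\mathcal Lw\big),$$
and similarly for $\vartheta$. Integrate by parts once in the first and third terms, and once in the term containing $\nabla^nF_4$. Since $\mu+\lambda>0$, the principal parts yield at least $\mathcal A_n$. Terms containing $\nabla\chi_n$ have compact support and a factor $\nabla^n(w,\vartheta)$, so they are negligible. All other terms are bounded by $C\mathcal A_n^{1/2}$ times the $L^2$ norm of one of
$$a^{-1/2}\nabla a\,\nabla^n(w,\vartheta),\qquad a^{-1/2}[\nabla^{n-1},a]\nabla^2(w,\vartheta),\qquad a^{-1/2}\nabla^{n-1}F_4 .$$
Expand the derivatives of $a=\bar ae^{-\phi}$. The products of several derivatives of $f$ are covered by (N2). The remaining terms are bounded pointwise by $C\jy^{k/2-1}|\nabla^i(w,\vartheta)|$ with $2\le i\le n$, or by $C\jy^{k/2-2}|\nabla w|$. They are covered by (N1).

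\emph{Coupling.} We have $\nabla^n(\Theta\nabla\phi)=\nabla(\Theta\nabla^n\phi)$ up to terms of the kind found in $\nabla^nF_2$. Likewise, $\nabla^n(\Theta\dv w)=\Theta\nabla^n\dv w$ up to such terms. Integrate by parts in the first of these. By \eqref{PW}, the four terms $\dv w$, $\Theta\nabla\phi$, $\nabla\vartheta$ and $\Theta\dv w$ then contribute, apart from negligible terms, at most
$$C\int\chi_n|\nabla^nf|\,|\nabla^{n+1}(w,\vartheta)|\,dy\le\frac12\mathcal A_n+C\int\chi_n\varrho|\nabla^nf|^2dy,$$
with $C$ independent of $m$. For $n=2$ the last integral is negligible, by \eqref{PW} and (N1). For $n=m$ it is at most $CE_m$.

Choose $m$ so large that $mb_0$ exceeds by $\beta/2$ the sum of the $m$-independent constants above. Adding the two estimates, we find that $\frac12E'+\frac\beta2E+\frac12\mathcal A$ is bounded by a negligible quantity. Since $\omega_1<\beta/2$, this proves \eqref{LY}.
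\end{proof}

\subsection{The linearized flow}
Write \eqref{PERT} as $\partial_\tau f=\mathscr Lf+\mathcal N(f)$, where $\mathscr L$ is the linearization at $f=0$. For a trapped solution, \eqref{EMB} and \eqref{AB} give $|a-\bar a|\le C\bar a|\phi|$ and $|\mathcal N(f)|\le C\jy^2\|f\|_X^2$. Hence
\begin{equation}\label{NL}
|\mathcal N(f)|_*\le C\|f\|_X^2 .
\end{equation}
If $g$ is bounded in $X$ and $\partial_\tau g=\mathscr Lg+F$, then
\begin{equation}\label{WEAK}
\frac d{d\tau}|g|_*^2\le C|g|_*^2+|F|_*^2 .
\end{equation}
To see this, multiply by $\jy^{-10}g$ and integrate by parts in the transport and diffusion terms and in $\bar\Theta\nabla\phi$. All remaining first order terms have bounded coefficients and act on the parabolic components. They are absorbed by the dissipation, because $\bar a\ge C^{-1}$. The derivative of $\bar a\jy^{-10}$ is harmless since $k<2$.

By \eqref{LY}, \eqref{NL} and \eqref{WEAK}, a trapped solution satisfies
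\begin{equation}\label{GROW}
\|f(\tau+\sigma)\|_X\le Ce^{C\sigma}\|f(\tau)\|_X .
\end{equation}
Together with Proposition \ref{PT}, this gives for each $N$ a number $\delta_N>0$ with the following property:
\begin{equation}\label{STEP}
\begin{gathered}
\text{if $f$ is trapped up to $\tau$ and }e^{\omega\tau}\|f(\tau)\|_X\le\delta_N,\\
\text{then $f$ exists and is trapped up to $\tau+N$.}
\end{gathered}
\end{equation}

\begin{proposition}\label{LIN}
The equation $\partial_\sigma g=\mathscr Lg$ defines a semigroup $e^{\sigma\mathscr L}$ on $X$, with norm at most $Ce^{C\sigma}$. The essential spectral radius of $e^{\mathscr L}$ is at most $e^{-\omega_1}$. For a trapped solution and $0\le\sigma\le N$,
\begin{equation}\label{APP}
|f(\tau+\sigma)-e^{\sigma\mathscr L}f(\tau)|_*\le C_N\|f(\tau)\|_X^2 .
\end{equation}
\end{proposition}

\begin{proof}
Solutions that are bounded in $X$ are unique, by \eqref{WEAK}. For existence, let $h\in C_c^\infty$ with $\|h\|_X\le\delta_N/2$, and take $f(\tau_0)=f_*+e^{-\omega\tau_0}h$. By \eqref{FSTAR} and \eqref{STEP}, this solution is trapped up to $\tau_0+N$ when $\tau_0$ is large. The functions $e^{\omega\tau_0}f(\tau_0+\sigma)$ are bounded in $X$. By \eqref{NL} and \eqref{WEAK}, they converge in $|\cdot|_*$ as $\tau_0\to\infty$, uniformly for $\sigma\in[0,N]$, to a solution of the linear equation with data $h$. The limit inherits \eqref{GROW} and the integrated form of \eqref{LY}. Linearity and density then define $e^{\sigma\mathscr L}$ on $X$, and
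$$\|e^{\sigma\mathscr L}h\|_X\le Ce^{-\omega_1\sigma}\|h\|_X+C_\sigma|h|_* .$$

By compactness, for every $\delta>0$ there is a closed subspace of finite codimension on which $|h|_*\le\delta\|h\|_X$. So $e^{\sigma\mathscr L}$ lies within $2Ce^{-\omega_1\sigma}$ of an operator of finite rank, for every $\sigma$. This gives the bound on the essential spectral radius; see \cite{Nus}. Finally, \eqref{APP} follows from \eqref{NL}--\eqref{GROW}.
\end{proof}

\section{Blow-up of the entropy: proof of Theorem \ref{MAIN}}\label{S4}

\begin{proof}[Proof of Theorem \ref{MAIN}]
\emph{Step 1. Splitting.}
Outside the disc of radius $e^{-\omega_1}$, the spectrum of $e^{\mathscr L}$ consists of isolated eigenvalues of finite multiplicity. Neither $X$ nor $e^{\mathscr L}$ depends on $\omega$. We may therefore choose $\omega$ in \eqref{OM} so that the spectrum misses the circle of radius $e^{-\omega}$. Let $\Pi$ be the spectral projection for the part outside this circle. It is real and has finite rank. For some $\omega_2\in(\omega,\omega_1)$,
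$$\|e^{\sigma\mathscr L}(I-\Pi)\|\le Ce^{-\omega_2\sigma}.$$
If the integer $N$ is large, the operator $A=e^{\omega N}e^{N\mathscr L}|_{\Pi X}$ satisfies $\|A^{-1}\|\le1/4$. By density, there is a finite dimensional space $\mathcal E\subset C_c^\infty$ that $\Pi$ maps isomorphically onto $\Pi X$.

\emph{Step 2. One time step.}
Let $\tau_n=\tau_0+nN$ and $g_n=e^{\omega\tau_n}f(\tau_n)$. Suppose that $f$ is trapped up to $\tau_n$ and $\|g_n\|_X\le\delta_N$. By \eqref{STEP} it is trapped up to $\tau_{n+1}$. By \eqref{APP}, for $0\le\sigma\le N$,
$$e^{\omega\tau_n}|f(\tau_n+\sigma)|_*\le\big(Ce^{-\omega_2\sigma}+C_Ne^{-\omega\tau_0}\big)\|g_n\|_X+C_N\|\Pi g_n\|_X .$$
Insert this into the integrated form of \eqref{LY}. Since $\omega_2<\omega_1$, we obtain
$$\|g_{n+1}\|_X\le\big(Ce^{-(\omega_2-\omega)N}+C_Ne^{-\omega\tau_0}\big)\|g_n\|_X+C_N\|\Pi g_n\|_X,$$
with $C$ independent of $N$. Fix $N$ large, and then take $\tau_0$ large. Then
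\begin{equation}\label{REC}
\|g_{n+1}\|_X\le\tfrac14\|g_n\|_X+C_N\|\Pi g_n\|_X .
\end{equation}
The difference $g_{n+1}-e^{\omega N}e^{N\mathscr L}g_n$ is bounded in $X$, and is $O(e^{-\omega\tau_0})$ in $|\cdot|_*$. A bounded sequence in $X$ that tends to zero in $|\cdot|_*$ tends to zero weakly, and $\Pi$ has finite rank. Therefore
\begin{equation}\label{UN}
\Pi g_{n+1}=A\Pi g_n+r_n,\qquad\|r_n\|_X\to0\ \text{ as }\tau_0\to\infty,
\end{equation}
uniformly in $n$ and in the solution.

\emph{Step 3. Choice of the data.}
Let $\delta>0$ be small, with $4C_N\delta\le\delta_N$. Take $\tau_0$ so large that $e^{\omega\tau_0}\|f_*\|_X\le\delta$ and that $\|r_n\|_X\le\delta$ in \eqref{UN}. Let $h\in C_c^\infty$ be small in $H^m$, in terms of $\delta$ and $\tau_0$. For $b$ in the closed ball $\mathcal B$ of radius $\delta$ in $\Pi X$, take
$$f(\tau_0)=f_*+e^{-\omega\tau_0}(h+e),\qquad\text{with }e\in\mathcal E\text{ determined by }\Pi g_0=b .$$
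Then $\|g_0\|_X\le C\delta\le\delta_N$. The function $e^{-\omega\tau_0}e$ is uniformly small and is supported in a fixed ball of the $y$ variable. So these data have $\theta_0>0$ and belong to the class of Section \ref{S3}.

By \eqref{REC} and induction, if $\|\Pi g_i\|_X\le2\delta$ for all $i\le n$, then $f$ is trapped up to $\tau_{n+1}$ and $\|g_{n+1}\|_X\le\delta_N$. On this set of $b$, the vector $r_n$ is defined. It is continuous in $b$, by Theorem \ref{LWP} and the weak continuity of $\Pi$.

Let $\varphi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\varphi_n=\prod_{i\le n}\varphi(\|\Pi g_i\|_X/\delta)$. As soon as one factor vanishes, set $\varphi_n=0$ and $\varphi_nr_n=0$. Then
$$b\longmapsto-\sum_{n\ge0}A^{-n-1}\varphi_nr_n$$
maps $\mathcal B$ continuously into itself. By Brouwer's theorem it has a fixed point. For this point, if $\varphi_i=1$ for all $i<n$, then \eqref{UN} gives
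$$\Pi g_n=-\sum_{i\ge n}A^{n-1-i}\varphi_ir_i,\qquad\|\Pi g_n\|_X\le\delta/3 .$$
So $\varphi_n=1$ for every $n$. The solution is therefore trapped for all $\tau\ge\tau_0$, that is, it is smooth on $[0,T)$.

\emph{Step 4. Conclusion.}
By \eqref{EMB}, we have $|f(y,\tau)|\le C\jy^{1/2}e^{-\omega\tau}$ and $\|\nabla f\|_\infty\le Ce^{-\omega\tau}$. Together with \eqref{PB1}, \eqref{PW} and $\dv\bar U(0)=1-2\beta\neq0$, this proves (i). It also gives
$$\rho(0,t)\simeq(T-t)^{1-2\beta},\qquad\theta(0,t)\simeq(T-t)^{2\beta-2},$$
so the formula in (ii) follows from \eqref{ENT}. In case (A), $\gamma$ is fixed and $\beta\to1$ as $\varepsilon\to0$, so $\alpha<0$. In case (B), $1-\beta\simeq\varepsilon^{1/2}$ while $\gamma-1=\varepsilon/\varpi$, so $\alpha>0$.

The choice $h=0$ gives data that are constant for $|x|\ge2$. General $h$ gives (iii), after rescaling $h$ and $\mathcal E$ to the original variables at $t=0$.
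\end{proof}

\section{Appendix}

We first recall the classical theorem of Briot and Bouquet, in the form used above.

\begin{lemma}\label{BB}
Let $F(x,Y)$ be analytic near $(0,Y_0)$, with $F(0,Y_0)=0$. Suppose that the eigenvalues of $A=F_Y(0,Y_0)$ have nonpositive real parts. Then $x\,dY/dx=F(x,Y)$ has a unique analytic solution near $x=0$ with $Y(0)=Y_0$. If $F$ and $Y_0$ depend analytically on parameters, the solution depends continuously on them.
\end{lemma}

\begin{proof}
The matrices $(n-A)^{-1}$, $n\ge1$, are uniformly bounded. So $x\frac d{dx}-A$ has a bounded inverse on the power series $\sum_{n\ge1}a_nx^n$ with norm $\sum|a_n|\delta^n$, uniformly in $\delta$. For small $\delta$, the equation for $Y-Y_0$ is a contraction on a small ball, locally uniformly in the parameters.
\end{proof}

For \eqref{LAY} we take $x=J$ and $Y=(G,\xi,P)$. The eigenvalues are $0$, $0$ and $-P_*/2$.

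For \eqref{ODE} we take $x=r^2$ and $Y=(G,\hat\Theta,\varrho,W,K)$, where $K=\hat\Theta'/r$. With $D=G+c^2\varrho\hat\Theta$, $Z=D+2W$ and $B=\beta-W$, the system reads
\begin{gather*}
rG'=x\varrho\big(BZ-(1-\beta)W\big),\qquad r\hat\Theta'=xK,\\
r\varrho'=\varrho(1-2\beta-D)/B,\qquad rW'=-D-3W,\\
rK'=-3K+\varpi\varrho\big((2-2\beta)\hat\Theta+xBK\big)+\varepsilon\varrho\hat\Theta D-(\varepsilon/c^2)Q .
\end{gather*}
The right sides vanish at $x=0$ if $D=1-2\beta=-3W$ and $K$ is chosen accordingly. The Jacobian there is triangular, with diagonal $0,0,-P/B,-3,-3$. The system is analytic in $\beta$, $c$, $\varpi$, $\varepsilon$ and $\varepsilon/c^2$, so the lemma applies up to $c=0$.

Finally we check \eqref{O1}--\eqref{O3}. Since $Z=-W-\partial W$, we have $\partial W=-(1+z)W$ and $D=(z-2)W$. The rest of \eqref{O1} is contained in \eqref{SIG}, because $d/d\sigma=B\partial$. With $P=\mathcal R\Gamma$, the first two equations of \eqref{ODE} give
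$$\partial G=\mathcal RW\big(Bz-(1-\beta)\big),\qquad\partial P=\mathcal R\Gamma\Big(\frac{1-2B-zW}B-\xi\Big).$$
Their sum equals $\partial D=W\partial z-(z-2)(z+1)W$, and this is \eqref{O2}. Multiplying the third equation of \eqref{ODE} by $r^2/\Theta$ and using
$$\frac{r^2}\Theta\Big(\Theta''+\frac2r\Theta'\Big)=\xi^2-\xi-\partial\xi$$
gives \eqref{O3}, and also the last line of \eqref{SIG}.

\end{document}
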